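\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}

\begin{document}

\title{Stable actions on real trees without finite presentability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20E08, 20F65, 20E06.}
\keywords{Real trees, stable actions, group splittings, simplicial approximation.}

\begin{abstract}
We prove that every action of a finitely generated group on an $\R$-tree satisfying the ascending chain condition is a limit of simplicial actions with controlled edge stabilizers. In particular, if the action is non-trivial then the group splits. This fails for actions that are only stable in the sense of Bestvina and Feighn. We also prove that Shalen's conjecture on small actions holds for all finitely generated linear groups, with no stability assumption.
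\end{abstract}
\maketitle

\section{Introduction}
The main use of an action on an $\R$-tree is to produce a splitting of the group, that is, an action on a simplicial tree without inversions and without a fixed vertex. Shalen \cite{Sh} asked whether a finitely generated group $G$ with a non-trivial (fixed point-free) action on an $\R$-tree $T$ must split. He also conjectured that if the arc stabilizers are \emph{small}, i.e., contain no non-abelian free subgroups, then $G$ splits over a small subgroup. Dunwoody \cite{Du} disproved the conjecture. Minasyan \cite{M}, building on joint work with Dunwoody, gave a negative answer to the question by constructing such a group with Serre's property (FA). The actions in these examples are unstable.

The positive results go back to Rips (see \cite{BF,GLP}) and use one of two notions of stability. An arc is \emph{stable} if all of its subarcs have the same pointwise stabilizer, and the action is \emph{BF-stable} if every arc contains a stable arc. The action satisfies the \emph{ascending chain condition} (ACC) if, whenever $I_1\supseteq I_2\supseteq\dots$ are arcs with lengths tending to $0$, their pointwise stabilizers are eventually constant. The ACC implies BF-stability.

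For \emph{finitely presented} groups, Bestvina and Feighn \cite{BF} showed that a non-trivial BF-stable action gives a splitting, and Guirardel \cite{G98} showed that a minimal BF-stable action is a limit of simplicial ones. However, groups that arise from limiting arguments are usually only known to be finitely generated. Sela \cite{Sela} stated a structure theorem for such groups under the ACC, assuming that tripod stabilizers are trivial. Guirardel \cite{G08} found a counterexample to that statement and observed that its proof needs the stabilizers of unstable arcs to be trivial. He then proved a splitting theorem under the ACC and two further hypotheses: the stabilizer of each unstable arc is finitely generated, and it is not properly contained in a conjugate of itself.

Our main result is that the ACC alone suffices, both for splitting and for approximation.

\begin{thm}\label{thm:main}
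Let $G$ be a finitely generated group acting on an $\R$-tree $T$, and suppose that the action satisfies the ACC. Then its length function is a pointwise limit of length functions of simplicial actions of $G$, in which every edge stabilizer $E$ fits into an exact sequence
\begin{equation}\label{eq:adm}
1\to N\to E\to \Z^k\to 1, \quad\mbox{where } k\ge 0 \mbox{ and } N \mbox{ fixes an arc of } T.
\end{equation}
The stabilizers of finitely many prescribed points of $T$ can be kept elliptic in these actions. In particular, if $G$ fixes no point of $T$ then $G$ splits over a subgroup of the form \eqref{eq:adm}.
\end{thm}

The difference between the two notions of stability, which is immaterial in \cite{BF,G98}, turns out to be essential here.

\begin{thm}\label{thm:example}
There is a finitely generated group with property (FA) that has a non-trivial BF-stable action on an $\R$-tree with locally finite arc stabilizers.
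\end{thm}

Thus the theorem of Bestvina and Feighn is false for finitely generated groups. Together, Theorems \ref{thm:main} and \ref{thm:example} answer Shalen's question for stable actions in both senses of the word.

The method also applies to unstable actions. A \emph{direction} is a germ of arcs issuing from a point. The directions of $T$ form a locally compact space $D(T)$, described in Subsection \ref{sub:dir}.

\begin{thm}\label{thm:count}
Let a finitely generated group $G$ act minimally and non-trivially on an $\R$-tree $T$. Suppose that $Z\subseteq D(T)$ is a non-empty closed invariant set such that only countably many subgroups occur as stabilizers of directions in $Z$. Then $G$ splits over a subgroup $E$ having a normal subgroup $N$ that fixes a direction in $Z$, with $E/N\cong\Z^k$ for some $k\ge0$. In particular, if a single direction has finite stabilizer, then $G$ splits over a virtually abelian subgroup.
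\end{thm}

So every counterexample to Shalen's question has uncountably many direction stabilizers, and `locally finite' cannot be replaced by `finite' in Theorem \ref{thm:example}. For linear groups we obtain Shalen's conjecture in full.

\begin{thm}\label{thm:linear}
Let $G$ be a finitely generated linear group over any field. If $G$ acts non-trivially on an $\R$-tree with small arc stabilizers, then $G$ splits over a virtually solvable subgroup.
\end{thm}

Splittings were obtained from certain unstable actions by Kapovich \cite{Ka} and by Guirardel and Levitt \cite[Sec.~9]{GL}, assuming finite presentability or a relative form of it. Actions with chain conditions and large arc stabilizers have recently been studied by Fioravanti \cite{Fi}.

The idea behind Theorem \ref{thm:main} is to filter $D(T)$ according to the failure of the stabilizer to be locally constant, as in the Cantor--Bendixson analysis, and to treat the last layer first. If there is more than one layer, the last one is a closed nowhere dense set on which the stabilizer is locally constant. In Section \ref{sec:fold} we split $G$ along any such set, regardless of what happens in its complement. The vertex groups act on subtrees avoiding the set, which allows a transfinite induction. The complexity used in Section \ref{sec:fold} comes from Scott's lemma and its versions due to Delzant and Guirardel \cite{Sc,Sw,G08}, and the folds are those of Stallings \cite{St}. The induction starts from actions with trivial arc stabilizers, which are treated in Section \ref{sec:triv} with the help of \cite{G98,G08,Sela}. Theorem \ref{thm:main} is proved in Section \ref{sec:main}, and Theorems \ref{thm:count} and \ref{thm:linear} in Section \ref{sec:unstable}. We begin with Theorem \ref{thm:example}, whose proof is short and independent of the rest.

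\section{A short proof that BF-stability is not enough}\label{sec:example}
We modify the folding sequence of \cite{M} by inserting a short segment of a line into each subdivided edge. In the limit these segments carry all the length. We write $H^g=gHg^{-1}$.

\subsection{The auxiliary groups}
Apply \cite[Lemma 6.3 and Theorem 6.5]{M} to the chain $\{1\}<\Sym(5)<\Sym(6)<\dots$, starting from the $(2,3,7)$ triangle group. This gives a quotient $P$ of the triangle group containing the chain, and elements $a_i\in P$, $i\ge1$, such that $a_i$ centralizes $\Sym(i+4)$ and $P=\langle \Sym(i+5),\Sym(i+5)^{a_i}\rangle$. The group $P$ is finitely generated, perfect and has (FA).

Put $H_i=\Alt(i+5)$ for $i\ge0$, $N=\bigcup_i H_i$ and $r=(1\,2)$. Since $r$ commutes with $a_i$, it normalizes $\langle H_i,H_i^{a_i}\rangle$. This subgroup therefore has index at most $2$ in the perfect group $P$, so
\begin{equation}\label{eq:P}
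a_i \mbox{ centralizes } H_{i-1}\quad\mbox{and}\quad P=\langle H_i,H_i^{a_i}\rangle .
\end{equation}

Let $A$ be the group of translations of a line $Y=\R$ by dyadic rationals. Let $C=(N\times A)\rtimes\langle r\rangle$, where $r$ conjugates $N$ as in $P$ and inverts $A$. Then $C$ acts on $Y$ with kernel $N$, and $r$ is the reflection in $0$. Set $M=C*_{N\langle r\rangle}P$. Let $b_i\in A$ be the translation by $|b_i|=4^{-i}$ for even $i$, and the identity (so $|b_i|=0$) for odd $i$.

\subsection{The limit group and property (FA)}
For $i\ge1$ take a copy $P_i$ of $P$ with an isomorphism $\beta_i:P\to P_i$, and put
$$L_i=M*_{H_{i-1}=\beta_i(H_{i-1})}P_i,\qquad \alpha_i=\beta_{i+1}(a_i)\in L_{i+1}.$$
Both $\alpha_i$ and $b_i$ centralize $H_{i-1}$ in $L_{i+1}$. Hence there is a homomorphism $\phi_i:L_i\to L_{i+1}$ which is the identity on $M$ and sends $\beta_i(g)$ to $g^{\alpha_ib_i}$. Its image contains $H_i$ and $H_i^{\alpha_ib_i}=H_i^{\alpha_i}$, so it is onto by \eqref{eq:P}. Let $L$ be the direct limit. The groups $M$ and $P_i$ embed in $L$, where we have
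\begin{equation}\label{eq:L}
P_i=P^{\alpha_ib_i},\qquad P_{i+1}=\langle H_i,H_i^{\alpha_i}\rangle,\qquad H_i\leqslant P,\qquad H_i^{\alpha_i}\leqslant P_i .
\end{equation}

\begin{lemma}\label{lem:FA}
For every $i$ we have $L=\langle P,P_i\rangle$. Moreover, $L$ has (FA).
\end{lemma}

\begin{proof}
By \eqref{eq:L} and induction, $\langle P,P_i\rangle$ contains $P_j$ for all $j\ge i$. So it contains $\alpha_j$, hence $P^{b_j}$, hence $r^{b_j}r=b_j^2$, for all $j\ge i$. The elements $b_j^2$ generate $A$. Thus $\langle P,P_i\rangle\supseteq\langle M,P_i\rangle=L$.

The rest follows \cite[Sec.~2.3]{M}. Let $L$ act on a simplicial tree without inversions, and let $d_i$ be the distance between the non-empty subtrees $\Fix(P)$ and $\Fix(P_i)$. Choose vertices $u\in\Fix(P)$, $v\in\Fix(P_i)$ realizing it, and any vertex $w\in\Fix(P_{i+1})$. By \eqref{eq:L} the centre of the tripod spanned by $u,v,w$ is fixed by $H_i$ and $H_i^{\alpha_i}$, hence by $P_{i+1}$. Therefore
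$$d_i\ge d_{i+1}+d\bigl(\Fix(P_{i+1}),\Fix(P_i)\bigr).$$
For odd $i$ the element $\alpha_i\in P_{i+1}$ conjugates $P$ to $P_i$, so the last term equals $d_{i+1}$. Consequently the integer $d_i$ vanishes for large $i$, and $L=\langle P,P_i\rangle$ fixes a vertex.
\end{proof}

\subsection{The limit tree}
\begin{proof}[Proof of Theorem \ref{thm:example}]
Put $\lambda_i=\sum_{j\ge i}2^{j-i}|b_j|$. Then $\lambda_i=2\lambda_{i+1}+|b_i|$ and $2^i\lambda_i\to0$.
Start with the Bass--Serre tree of $L_i=C*_{N\langle r\rangle}P*_{H_{i-1}}P_i$. Equivariantly replace the vertex $C$ by the line $Y$, attaching the edge that leads to $P$ at $0$, and shrink the edges in this orbit to points. Give length $\lambda_i$ to the remaining edges, and call them \emph{short}. We get an $\R$-tree $T_i$ in which the lines $gY$, $gC\in L_i/C$, pairwise share at most one point. Let $o=0\in Y$ and $o_i$ be the points corresponding to $P$ and $P_i$.

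Define a $\phi_i$-equivariant $1$-Lipschitz surjection $T_i\to T_{i+1}$ as the identity on $Y$, sending $[o,o_i]$ to the path through
$$o,\quad o_{i+1},\quad \alpha_io,\quad \alpha_ib_io .$$
This is well defined, because the path has length $\lambda_i$, is fixed by $H_{i-1}$, and ends at a point fixed by $\phi_i(P_i)$. The path consists of two short edges and a segment of $\alpha_iY$.

The metrics of the trees $T_i$ pull back to a decreasing sequence of pseudometrics on $T_1$. Let $T$ be the metric space associated to their limit. It is connected and $0$-hyperbolic, hence an $\R$-tree (see \cite{Ch}), and $L$ acts on it. The line $Y$ embeds isometrically in $T$ and $A$ translates it, so the action is non-trivial.

Suppose that $g\in L$ fixes an arc $J\subseteq Y$ in $T$, and lift $g$ to $L_1$. For large $i$ the lift moves the endpoints of $J$ in $T_i$ so little that $gJ\cap J$ is an arc. Its image in $L_i$ then lies in $C$, and so $g\in N$. Thus every arc of $Y$ has stabilizer $N$.

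Finally, let $I$ be any arc of $T$. It is covered by the image of a path in $T_1$ meeting $m$ short edges, say. In $T_i$ this path becomes a union of finitely many segments of lines and a part of length at most $2^{i-1}m\lambda_i$. For large $i$ this is less than the length of $I$. Hence $I$ has a subarc in a translate of $Y$. So the action is BF-stable, and each arc stabilizer lies in a conjugate of the locally finite group $N$. Lemma \ref{lem:FA} completes the proof.
\end{proof}

\section{Preliminaries}
All groups are countable and all actions on $\R$-trees are isometric. An \emph{arc} is a non-degenerate segment. A \emph{subtree} is a non-empty convex subset, not necessarily closed, and a \emph{finite subtree} is the convex hull of a finite set. An action is \emph{simplicial} if it comes from a simplicial tree with invariant positive edge lengths. An oriented edge $e$ has origin $e_-$, terminus $e_+$ and reverse $\bar e$. The stabilizer of a point, direction, vertex or oriented edge $x$ is denoted by $G_x$. The length function of an action on $T$ satisfies
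\begin{equation}\label{eq:length}
\ell_T(g)=\max\{0,\ d(x,g^2x)-d(x,gx)\}\quad\mbox{for every } x\in T.
\end{equation}

\subsection{The space of directions}\label{sub:dir}
Let $G$ act on $T$. Two arcs $[x,y]$ and $[x,z]$ represent the same \emph{direction}, with \emph{base point} $x$, if they overlap in an arc. For a subtree $Y$, let $D(Y)$ be the set of directions represented by arcs in $Y$. We give $D(T)$ the topology with basis $\{D(I)\mid I \mbox{ an arc}\}$. If $I$ is identified with $[a,b]\subset\R$, then
$$D(I)=\{t^+\mid a\le t<b\}\cup\{t^-\mid a<t\le b\},$$
where $t^+$ points towards $b$ and $t^-$ towards $a$. Order this set by base points, with $t^-<t^+$. Its topology is then the order topology, which is compact and Hausdorff. So $D(K)$ is compact for every finite subtree $K$.

An element fixes a direction if and only if it fixes some representing arc pointwise. Hence $\{\eta\mid g\in G_\eta\}$ is open and closed for each $g\in G$.

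For a closed invariant set $Z\subseteq D(T)$, let $Z'$ be the set of points of $Z$ at which the map $Z\ni\eta\mapsto G_\eta$ is not locally constant. It is again closed and invariant. We call $Z$ \emph{tame} if $Z'=\emptyset$.

\begin{lemma}\label{lem:derived}
Let $Z$ be non-empty, closed and invariant.
\begin{itemize}
\item[(i)] If $\{G_\eta\mid\eta\in Z\}$ is countable, then $Z'\ne Z$.
\item[(ii)] If the ACC holds, then $Z'\neq Z$, the set $D(T)'$ is nowhere dense, and every $G_\eta$ fixes an arc representing $\eta$.
\end{itemize}
\end{lemma}

\begin{proof}
The fibres of $\eta\mapsto G_\eta$ are closed, so (i) follows from Baire's theorem. For (ii), let $I$ be an arc with $Z\cap D(I)\ne\emptyset$. If $G_\eta$ is not constant on this set, then one of these groups is larger than the stabilizer of $I$. So there is an arc $J\subset I$ of at most half the length, with a larger stabilizer and with $Z\cap D(J)\neq\emptyset$. By the ACC this can be repeated only finitely often. This gives the first claim, and for $Z=D(T)$ the second. The third follows by applying the ACC to arcs representing $\eta$.
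\end{proof}

\subsection{Cells and blocks}
Let $X\subseteq D(T)$ be closed and invariant. The set $D([x,z])$ is the symmetric difference of $D([x,y])$ and $D([y,z])$. Hence `$X\cap D([x,y])=\emptyset$' is an equivalence relation on $T$. Its classes are subtrees, which we call \emph{$X$-cells}. For cells $c,c'$ put
$$X(c,c')=X\cap D([x,y]),\quad\mbox{where } x\in c,\ y\in c'.$$
This compact ordered set does not depend on $x,y$, and it is empty only if $c=c'$. Suppose that $c\ne c'$, and let $\eta$ be its first element, with base point $q$. Then
\begin{equation}\label{eq:first}
\mbox{either } q\in c, \quad\mbox{or } \eta \mbox{ points towards } x \mbox{ and } [x,q)\subseteq c.
\end{equation}

\begin{lemma}\label{lem:cells}
{\rm(i)} If the sets $X(c_{i-1},c_i)$, $1\le i\le m$, are non-empty and consecutive ones are disjoint, then $X(c_0,c_m)$ is their concatenation.

{\rm(ii)} An element $g$ preserves each of two distinct cells $c,c'$ if and only if it fixes every direction in $X(c,c')$.
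\end{lemma}

\begin{proof}
(i) Assume the claim for $c_0,\dots,c_i$. The set $X(c_i,c_0)\cap X(c_i,c_{i+1})$ is an initial segment of $X(c_i,c_0)$. It misses the non-empty initial segment $X(c_i,c_{i-1})$, so it is empty. The claim for $c_0,\dots,c_{i+1}$ follows.

(ii) If $g$ preserves both cells, it preserves $X(c,c')$ with its order. It fixes the first element and, being an isometry, all the others. Conversely, if $g$ fixes the first element then it fixes a point of $c$ by \eqref{eq:first}. The same applies to $c'$.
\end{proof}

Let $\theta$ be a locally constant equivariant map from $X$ to a $G$-set. Declare $\eta,\eta'\in X$ equivalent if there is an arc $I$ such that $\eta,\eta'\in D(I)$ and $\theta$ is constant on $X\cap D(I)$. This is transitive, since any two directions in a subtree lie in a common arc of that subtree. The classes are called \emph{blocks}. Let $S_\theta$ be the bipartite graph in which a cell $c$ is joined to a block $B$ when $\emptyset\ne X(c,c')\subseteq B$ for some $c'$.

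\begin{lemma}\label{lem:blocks}
If $c,c'$ are both adjacent to $B$, then $X(c,c')\subseteq B$. The graph $S_\theta$ is a tree.
\end{lemma}

\begin{proof}
By the definitions, $c$ and $c'$ both meet a connected union of three arcs $I$, each with $X\cap D(I)\subseteq B$. This proves the first claim. By compactness every arc can be cut into finitely many arcs $I$ such that $X\cap D(I)$ is empty or lies in one block, so $S_\theta$ is connected. Along an embedded cycle $c_0,B_1,c_1,\dots,B_m,c_m=c_0$ the sets $X(c_{i-1},c_i)\subseteq B_i$ would be non-empty and disjoint, contrary to Lemma \ref{lem:cells}(i).
\end{proof}

\subsection{Approximations and decompositions}
A non-empty finite set $\Sigma\subset T$ is \emph{generating} if $G$ is generated by the groups $G_x$, $x\in\Sigma$, together with finitely many elements $g$ satisfying $g\Sigma\cap\Sigma\ne\emptyset$. The action has \emph{finite type} if such a set exists; equivalently, $G$ is finitely generated relative to finitely many point stabilizers. A finite set containing a generating set is generating. If $\Sigma$ is generating and $s$ is an equivariant map from $G\Sigma$ to a tree, then the translates of the convex hull of $s(\Sigma)$ have connected union.

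The action is \emph{approximable} if for every finite $\Sigma\subset T$ and $\e>0$ there are a simplicial $G$-tree $R$, with edge stabilizers of the form \eqref{eq:adm}, and an equivariant map $f:G\Sigma\to R$ such that
$$|d(f(x),f(y))-d(x,y)|<\e\quad\mbox{for all } x,y\in\Sigma .$$

A \emph{decomposition} over a generating set $\Sigma$ consists of the following equivariant data:
\begin{itemize}
\item a simplicial $G$-tree $S$ with finite quotient and no inversions;
\item a subtree $T_v\subseteq T$ for each vertex $v$ (these may overlap arbitrarily);
\item a point $p_e\in T_{e_-}$ for each oriented edge $e$;
\item a map $s:G\Sigma\to V(S)$ with $x\in T_{s(x)}$.
\end{itemize}
For $x,y\in\Sigma$, let $e_1\dots e_m$ be the geodesic from $s(x)$ to $s(y)$. Let $d_S(x,y)$ be the length of the broken geodesic in $T$ through $x,p_{e_1},p_{\bar e_1},\dots,p_{e_m},p_{\bar e_m},y$. The \emph{defect} is the maximum of $d_S(x,y)-d(x,y)\ge0$ over $x,y\in\Sigma$.

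The \emph{vertex actions} $(G_v,T_v)$ have finite type. Indeed, $G_v$ is finitely generated relative to finitely many groups $G_e$ with $e_-=v$ and $G_x$ with $s(x)=v$ (see \cite[Lemma 1.12]{G08} and its proof), and each of these fixes a point of $T_v$.

\begin{lemma}\label{lem:glue}
An action of finite type is approximable if, over every sufficiently large generating set, it has decompositions of arbitrarily small defect with approximable vertex actions.
\end{lemma}

\begin{proof}
For one vertex $v$ in each orbit choose an approximation $(R_v,f_v)$ of $(G_v,T_v)$, and transport it by $G$. There are finitely many orbits of edges and finitely many geodesics between points of $s(\Sigma)$. So we can arrange that $f_v$ is defined at all the points $p_e$ with $e_-=v$ and on $s^{-1}(v)$, and that the finitely many distances occurring in the sums $d_S(x,y)$ are almost preserved. Subdivide the trees $R_v$ so that the images of these points are vertices. Join $f_{e_-}(p_e)$ to $f_{e_+}(p_{\bar e})$ by an edge of length $d(p_e,p_{\bar e})$, or identify them if this length is $0$. The stabilizer $G_e$ of a new edge fixes the arc $[p_e,p_{\bar e}]$. In the resulting tree, the distance from $f_{s(x)}(x)$ to $f_{s(y)}(y)$ is as close to $d_S(x,y)$ as we wish.
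\end{proof}

If $X=D(T)$ then cells are points, and each block equals $D(Y)$, where $Y$ is the subtree of points adjacent to it. We call $Y$ a block as well.

\begin{lemma}\label{lem:cover}
Let $\theta$ be locally constant and equivariant on $D(T)$. Over any generating set there is a decomposition of defect $0$ in which every vertex action is the action on a point, or the action of the setwise stabilizer of a block on that block.
\end{lemma}

\begin{proof}
Let $S$ be the convex hull of $G\Sigma$ in $S_\theta$, let $s(x)=x$, and put $p_e=p_{\bar e}=z$ for an edge joining a point $z$ to a block. The defect vanishes by Lemmas \ref{lem:blocks} and \ref{lem:cells}(i).
\end{proof}

\subsection{Results from Rips theory}
We will use the following two theorems. The first is due to Sela \cite{Sela} for finitely generated groups. It is the relative version of the Main Theorem of \cite{G08}, in the case of trivial arc stabilizers.

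\begin{thm}\label{thm:Sela}
Let $G$ act minimally and non-trivially on $T$ with trivial arc stabilizers, and let $\Sigma$ be generating. Then either $G$ has a splitting with trivial edge stabilizers in which the groups $G_x$, $x\in\Sigma$, are elliptic, or there is an invariant family of non-degenerate subtrees $Y$ with the following properties. Distinct members share at most one point, and every arc is covered by finitely many members. The action of the stabilizer of $Y$ on $Y$ is simplicial, or is an action of a finitely generated group on a line, or is dual to an arational measured foliation on a compact $2$-orbifold.
\end{thm}

In the last two cases the stabilizer of $Y$ and its point stabilizers are finitely presented.

\begin{thm}[Guirardel \cite{G98}]\label{thm:G98}
A minimal action of a finitely presented group with trivial arc stabilizers is a limit, in the sense of length functions, of simplicial actions with finitely generated free abelian edge stabilizers.
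\end{thm}

A non-trivial minimal action is \emph{irreducible} if it has no invariant line or end. For such actions every arc lies in the axis of some element, and, for finitely generated groups, convergence of length functions is the same as equivariant Gromov convergence \cite{Pa}.

\section{Construction of the splitting}\label{sec:fold}
Throughout this section $G$ acts on $T$ with a generating set $\Sigma$, and $X\subseteq D(T)$ is closed, invariant, tame and nowhere dense. No chain condition is assumed.

A \emph{model} is a connected $G$-graph $S$ with finite quotient and no inversions, together with equivariant maps $c$ from $V(S)$ to the set of $X$-cells and $s:G\Sigma\to V(S)$, such that $x\in c(s(x))$ for all $x$ and
\begin{equation}\label{eq:model}
X_e:=X(c(e_-),c(e_+))\ne\emptyset \quad\mbox{and}\quad G_\eta=G_e \mbox{ for all } \eta\in X_e,
\end{equation}
for every edge $e$. An edge path is \emph{tight} if consecutive edges have disjoint sets $X_e$. By Lemma \ref{lem:cells}(i), a closed tight path has no edges.

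\begin{prop}\label{prop:model}
There is a model $S$ which is a tree, and in which the geodesic from $s(x)$ to $s(y)$ is tight for all $x,y\in\Sigma$.
\end{prop}

\subsection{Existence and complexity of models}
If a graph satisfies all the requirements except for the absence of inversions, we can turn it into a model. Indeed, an element inverting $e$ swaps the cells $c(e_-)$ and $c(e_+)$. So it fixes the midpoint $m$ of the (possibly degenerate) bridge between their closures, and $m$ lies in neither cell. Subdivide $e$ into two edges, and assign the cell of $m$ to the new vertex.

Models exist. As $X$ is tame, each segment $[x,y]$ with $x,y\in\Sigma$ can be cut into finitely many arcs $I$ such that $G_\eta$ is constant on $X\cap D(I)$. Take as vertices the translates of the cells containing $\Sigma$ or the endpoints of these arcs. Take as edges the translates of the pairs of distinct cells containing the two endpoints of one arc. This graph is connected because $\Sigma$ is generating, and \eqref{eq:model} holds by Lemma \ref{lem:cells}(ii). It remains to remove inversions.

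Give a vertex $v$ \emph{weight} $2$ if $G_v=G_e$ for all edges $e$ at $v$, and weight $1$ otherwise. The \emph{complexity} of a model is
$$\kappa(S)=2\cdot\#\{\mbox{orbits of unoriented edges}\}-\sum_{v\in G\backslash V(S)}{\rm weight}(v).$$
Since the quotient graph is connected, $\kappa(S)\ge-2$. A model of least complexity will be called \emph{optimal}.

\subsection{Subdivision}
The next lemma is a case of Imanishi's theorem (see \cite[Sec.~3]{GLP}); we include a proof.

\begin{lemma}\label{lem:Imanishi}
Let $I$ be a finite disjoint union of arcs. Let $\Phi$ be a finite set of isometries between subarcs of $I$, closed under inverses. Let $Z\subseteq I$ be the closure of the set of base points of the $\Phi$-orbit of a direction $\eta$. If $Z$ is nowhere dense, then the orbit of $\eta$ is finite.
\end{lemma}

\begin{proof}
Suppose that the orbit, and hence $Z$, is infinite. Note that $h(z)\in Z$ whenever $z\in Z$ is interior to the domain of $h\in\Phi$. Let $F$ be the set of endpoints of the components of $I$ and of the domains. Call the components of $I\setminus(Z\cup F)$ \emph{gaps}. There are infinitely many gaps, and only finitely many \emph{exceptional} ones with an endpoint in $F$. Choose a gap $J$ shorter than all the exceptional gaps.

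The closure of $J$ misses $F$. So if it meets the domain of $h\in\Phi$, it lies in the interior of that domain. Then $hJ$ is an open interval missing $Z$, with endpoints in $Z$. Its closure misses $F$, as otherwise $hJ$ would contain an exceptional gap. Thus $hJ$ is a gap of the same length as $J$.

There are finitely many gaps of this length, so an endpoint $z\in Z$ of $J$ has a finite orbit disjoint from $F$. Then all points close to $z$ have finite orbits. One of them is the base point of a direction in the orbit of $\eta$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:subdivide}
Let $\mathcal E$ be a finite set of edges of a model $S$. Then $S$ can be subdivided to a model of the same complexity so that, for any edges $f,f'$ obtained by subdividing edges from $\mathcal E$, the sets $X_f$ and $X_{f'}$ are equal or disjoint.
\end{lemma}

\begin{proof}
Let $e_1,\dots,e_n$ represent the orbits of unoriented edges. Let $I_k$ be an arc joining the cells at the two ends of $e_k$, and put
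$$I=\bigsqcup_k I_k,\qquad \widetilde X=\bigsqcup_k X_{e_k}\subseteq D(I).$$
Write each edge of $\mathcal E$, up to orientation, as $ge_k$. For each pair $ge_k$, $g'e_l$ the element $h=g'^{-1}g$ restricts to an isometry from $I_k\cap h^{-1}I_l$ into $I_l$. Let $\Phi$ consist of those restrictions that have non-degenerate domains. They preserve $\widetilde X$. Since $X$ is closed and nowhere dense, every arc has a subarc $J$ with $X\cap D(J)=\emptyset$. Hence the base points of $\widetilde X$ are nowhere dense, and all $\Phi$-orbits in $\widetilde X$ are finite by Lemma \ref{lem:Imanishi}.

Call a pair of consecutive elements of some $X_{e_k}$ a \emph{cut}. For $h\in\Phi$ the set $\widetilde X_h=\widetilde X\cap D({\rm dom}\, h)$ is an open and closed interval in some $X_{e_k}$. By compactness, if it is non-empty then each of its ends is given by a cut or is an end of $X_{e_k}$. Start with these finitely many cuts. Whenever both members of a chosen cut lie in $\widetilde X_h$, add its image under $h$, which is again a cut. As orbits are finite, we obtain finitely many cuts in all. They divide $\widetilde X$ into finitely many intervals, called \emph{pieces}. By construction, a piece meeting $\widetilde X_h$ lies in $\widetilde X_h$ and is mapped by $h$ onto a piece.

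For each chosen cut in $X_{e_k}$, pick a point dividing $I_k$ into two arcs that separate the members of the cut. Subdivide $e_k$ correspondingly and assign to the new vertices the cells of these points. By Lemma \ref{lem:cells}(ii), $G_{e_k}$ preserves these cells, so the subdivision extends equivariantly. The result is a model in which the new vertices have weight $2$, so the complexity is unchanged. If $U\subseteq X_{e_k}$ and $U'\subseteq X_{e_l}$ are pieces with $gU\cap g'U'\ne\emptyset$, then $hU=U'$, that is, $gU=g'U'$.
\end{proof}

\subsection{Folding}
\begin{lemma}\label{lem:fold}
Let $e_1\neq e_2$ be edges of an optimal model $S$ with a common origin $v$ and with $X_{e_1}=X_{e_2}$. Let $q:S\to S^*$ be the quotient map identifying $ge_1$ with $ge_2$ for all $g\in G$. Then $S^*$ is an optimal model, and $q$ is injective on fundamental groups.
\end{lemma}

\begin{proof}
Let $w_i$ be the terminus of $e_i$. Taking the symmetric difference of $X_{e_1}$ and $X_{e_2}$ gives $c(w_1)=c(w_2)$, so $c$ and $s$ descend to $S^*$. By Lemma \ref{lem:cells}(ii) and \eqref{eq:model}, the stabilizer of an oriented edge of $S$ is the full stabilizer of the ordered pair of cells at its ends. Hence stabilizers of oriented edges do not change, and \eqref{eq:model} holds in $S^*$. For the same reason $H:=G_{e_1}=G_{e_2}$, and $e_2\notin Ge_1$.

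Suppose that $e_2=g\bar e_1$. Then $g$ swaps $c(v)$ and $c(w_1)$, so $g^2\in H$ and $w_2=gv=g^2w_1=w_1$. The fold changes neither the vertices nor their weights, and it makes one orbit of edges inverted. Removing the inversions keeps the number of edge orbits and adds an orbit of vertices. The complexity drops, which is impossible.

So $e_1,e_2$ lie in different orbits of unoriented edges, and $S^*$ is a model with one edge orbit fewer. By optimality the total weight drops by at least $2$. Only the orbits of $w_1$ and $w_2$ are affected. If these orbits coincide, or both have weight $1$, the drop is at most $1$. Hence they are distinct and, say, $w_1$ has weight $2$. Then $G_{w_1}=H\leqslant G_{w_2}$, so $q(w_2)$ has stabilizer $G_{w_2}$, and it has weight $2$ if $w_2$ does. The drop is therefore exactly $2$, and $S^*$ is optimal.

For $u=gw_1$ let $\tau_u$ be the path $g(\bar e_1e_2)$ from $gw_1$ to $gw_2$; it is well defined because $G_{w_1}=H$. For all other vertices let $\tau_u$ be constant. Each vertex of $S^*$ has a unique preimage outside $Gw_1$, and each edge has a unique preimage $f$ outside $Ge_1\cup G\bar e_1$. Define $j:S^*\to S$ by sending a vertex to this preimage and $q(f)$ to the path $\tau_{f_-}^{-1}f\,\tau_{f_+}$. Then $jq(f)$ is homotopic to $\tau_{f_-}^{-1}f\,\tau_{f_+}$, relative to endpoints, for every edge $f$, including $f=ge_1$. So $jq$ is homotopic to the identity.
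\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:model}]
Consider finitely many edge paths in an optimal model. By Lemma \ref{lem:subdivide} we may assume that the sets $X_e$ of their edges are pairwise equal or disjoint. If one of the paths is not tight, it has a subpath $\bar e_1e_2$ with $X_{e_1}=X_{e_2}$. Fold $e_1$ with $e_2$ if they are distinct, and delete the resulting backtrack. This shortens the paths, and the sets $X_e$ remain equal or disjoint. By Lemma \ref{lem:fold}, finitely many steps give a $\pi_1$-injective map to an optimal model in which all the paths are homotopic, relative to endpoints, to tight ones.

Applied to a closed path, this shows that the path is null-homotopic. Thus every optimal model is a tree. Now apply the same procedure to paths joining the points of $s(\Sigma)$. The resulting tight paths have no backtracks, so they are geodesics.
\end{proof}

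\section{Actions with trivial arc stabilizers}\label{sec:triv}
\begin{prop}\label{prop:triv}
Every action of finite type with trivial arc stabilizers is approximable.
\end{prop}

Theorem \ref{thm:Sela} says nothing about $T$ when $G$ is freely decomposable, and this is the case that needs work. We will use repeatedly that, when arc stabilizers are trivial, a point outside an invariant subtree has trivial stabilizer, since this stabilizer fixes the direction towards the subtree.

\begin{lemma}\label{lem:fp}
An action with trivial arc stabilizers is approximable if $G$ and all point stabilizers are finitely presented.
\end{lemma}

\begin{proof}
We may assume that $|\Sigma|\ge2$. Choose representatives $x\in\Sigma$ of the orbits in $G\Sigma$. Embed $G_x\times\Z$ in a finitely presented group $E_x$ with (FA); one can take a quotient of the $(2,3,7)$ triangle group, which is SQ-universal \cite{Ne}. Let $\widehat G$ be the amalgam of $G$ with the groups $E_x$ along the subgroups $G_x$. It is finitely presented. It acts with trivial arc stabilizers on a tree $\widehat T$ made of copies of $T$ glued at points, in which $E_x$ fixes $x$. The minimal subtree of $\widehat T$ is irreducible and contains $\Sigma$.

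By Theorem \ref{thm:G98} and \cite{Pa}, this subtree is an equivariant Gromov limit of simplicial $\widehat G$-trees $R$ with finitely generated free abelian edge stabilizers. The point of $R$ approximating $x$ is almost fixed by a finite generating set of $E_x$. As $E_x$ has a fixed point in $R$, this point is close to some $f(x)\in\Fix(E_x)$. Extend $f$ equivariantly to $G\Sigma$, and restrict the action to $G$.
\end{proof}

\subsection{Unfolding along a free splitting}
In this subsection the action on $T$ is minimal and irreducible, with trivial arc stabilizers and a generating set $\Sigma$. We fix a splitting $S$ of $G$ with trivial edge stabilizers and a single orbit $Ge_0$ of unoriented edges, in which the groups $G_x$, $x\in\Sigma$, are elliptic.

For a finite subtree $K\subset T$ put $K_{ge_0}=gK$. Let $T_K$ be the quotient of $V(S)\times T$ obtained by identifying $(e_-,x)$ with $(e_+,x)$ for all edges $e$ and all $x\in K_e$. It is an $\R$-tree with the diagonal action of $G$, and every arc of $T_K$ is a finite union of arcs lying in copies of $T$. The projection $\pi:T_K\to T$ is isometric on each copy. Hence $T_K$ has trivial arc stabilizers, its length function satisfies $\ell_K\ge\ell_T$, and its minimal subtree $M_K$ is irreducible.

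The distance from $(u,x)$ to $(v,y)$ is the least length of a path in $T$ from $x$ to $y$ which visits the trees $K_e$, $e\subset[u,v]$, in order. It depends continuously on $K$ in the Hausdorff metric, and by \eqref{eq:length} so does $\ell_K(g)$. If $\ell_K=\ell_T$, then $\pi$ is isometric on every axis, and so it is an isometry from $M_K$ onto $T$.

The next lemma is an analogue of the fact that narrowing the bands of a system of isometries with independent generators creates finite orbits (cf.\ \cite{GLP}).

\begin{lemma}\label{lem:discrete}
If $\ell_K\ne\ell_T$, then some $G$-orbit in $D(M_K)$ has finite intersection with $D(I)$ for every arc $I\subset M_K$.
\end{lemma}

\begin{proof}
Suppose not. The action on $M_K$ has finite type, so there is a finite subtree $Q\subset M_K$ such that every arc is covered by finitely many translates of $Q$. Every orbit of directions then meets $D(Q)$ in an infinite set. Hence every orbit of points of $M_K$ meets $Q$ in an infinite set.

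Since $\pi$ is not isometric on $M_K$, there are an arc $J\subset T$ and vertices $u,v$ such that $\{u\}\times J$ and $\{v\}\times J$ are disjoint arcs of $M_K$. Shrink $J$ so that for each edge $f\subset[u,v]$ it is contained in $K_f$ or disjoint from $K_f$. Moving $u$ and $v$ towards each other, we may assume that $J$ misses $K_e$ and $K_{e'}$, where $e$ and $e'$ are the first and last edges of $[u,v]$.

For $x,y\in J$ write $x\sim_u y$ if $(u,x)$ and $(u,y)$ lie in one $G$-orbit in $T_K$, and define $\sim_v$ similarly. We discard the countably many points with non-trivial stabilizer in $T$. Almost all classes of $\sim_u$ are infinite. Indeed, let $W$ be the Borel set of least points of finite classes. The translates of $\{u\}\times W$ are disjoint, so
$$\int_W\#\{g\in G\mid g(u,x)\in Q\}\,dx\le {\rm length}(Q).$$
The integrand is infinite, so $W$ is null, and so is the union of the finite classes. The same holds for $\sim_v$.

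We claim that there is no cycle
$$x_0\sim_u x_1\sim_v x_2\sim_u\dots\sim_v x_{2m}=x_0\qquad(m\ge1)$$
in which consecutive points are distinct. Given such a cycle, let $g_i$ be the unique element with $g_ix_i=x_0$. Let $\overline S$ be the tree obtained from $S$ by collapsing all edges $f$ with $x_0\in K_f$. Two vertices $w,w'$ have the same image in $\overline S$ exactly when $(w,x_0)=(w',x_0)$ in $T_K$. Thus $g_iu$ and $g_{i+1}u$ have the same image for even $i$, and so do $g_iv$ and $g_{i+1}v$ for odd $i$. The images of the paths $g_i[u,v]$, taken with alternating orientations, form a closed path in $\overline S$. The edges $g_ie$ and $g_ie'$ are not collapsed. They differ from $g_{i+1}e$ and $g_{i+1}e'$ respectively, because $g_i\ne g_{i+1}$ and edge stabilizers are trivial. So the closed path has no backtracks, which is absurd. This proves the claim.

Restrict to a conull Borel subset of $J$, invariant under both relations, on which all classes are infinite. There are Borel automorphisms $\varphi_u,\varphi_v$ of this set without periodic points, whose orbits lie in classes of $\sim_u$ and $\sim_v$ respectively \cite[Lemma 3.25]{JKL}. They are piecewise isometries with countably many pieces, so they preserve Lebesgue measure. By the claim they generate a free action of the free group of rank $2$. The orbits of this action lie in the orbits of a countable subgroup of the solvable group ${\rm Isom}(\R)$, so its orbit relation is amenable. But a free action of a non-amenable group preserving a finite measure has non-amenable orbit relation (see \cite{KM}). This is a contradiction.
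\end{proof}

\subsection{Proof of Proposition \ref{prop:triv}}
For a generating set $\Sigma$, let $\rho_\Sigma$ be the largest number of non-trivial factors in a free product decomposition of $G$ in which each $G_x$, $x\in\Sigma$, is conjugate into a factor. It is finite: killing at most $|\Sigma|$ factors leaves a group of bounded rank, and Grushko's theorem applies. It does not increase as $\Sigma$ grows. Let $\rho(G,T)$ be its least value. We argue by induction on $\rho(G,T)$, and consider only sets $\Sigma$ with $\rho_\Sigma=\rho(G,T)$.

Call a decomposition over $\Sigma$ \emph{free} if its tree has trivial edge stabilizers and no fixed vertex. For a free decomposition, $\rho(G_v,T_v)<\rho(G,T)$ for every $v$. Indeed, $G=G_v*B$, where $B\ne\{1\}$ contains conjugates of the vertex groups from the other orbits. Any free product decomposition of $G_v$ relative to the stabilizers of the points of $s^{-1}(v)$ therefore gives one of $G$ with an extra factor. By induction, the vertex actions of a free decomposition are approximable.

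\medskip\noindent{\bf Step 1: reduction to irreducible actions.}
If $G$ fixes a point $q$, it freely permutes the directions at $q$. The convex hull of $G\Sigma\cup\{q\}$ is then simplicial, with trivial edge stabilizers, and the action is approximable.

Otherwise $G$ contains a hyperbolic element and has a minimal subtree $T_0$. Points outside $T_0$ have trivial stabilizers, so $(G,T_0)$ has finite type and $\rho(G,T_0)=\rho(G,T)$. Let $\rm pr$ be the projection to the closure of $T_0$. Consider the star with central vertex tree $T_0$ and with a leaf for each $q\in{\rm pr}(G\Sigma)$, carrying the tree ${\rm pr}^{-1}(q)$. Put $s={\rm pr}$. Attach the edge at $q$ on both sides if $q\in T_0$; if $q\notin T_0$, then $G_q=\{1\}$ and we use a nearby point of $T_0$ on the central side. The defect is arbitrarily small, and the leaf actions have fixed points. By Lemma \ref{lem:glue} we may assume that $T=T_0$.

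If $T$ is a line, then $G$ is finitely generated and virtually abelian, and Lemma \ref{lem:fp} applies. If $G$ fixes an end, then commutators fix rays, so $G$ is abelian and $T$ is again a line. Thus we may assume that the action is irreducible.

\medskip\noindent{\bf Step 2: reduction to the freely decomposable case.}
Suppose that the second alternative of Theorem \ref{thm:Sela} holds. Let $\theta(\eta)$ be the member $Y$ of the family with $\eta\in D(Y)$. This map is locally constant, and its blocks are the members of the family. The action is approximable by Lemmas \ref{lem:cover}, \ref{lem:fp} and \ref{lem:glue}. So we may assume that for every $\Sigma$ there is a splitting $S$ as in the previous subsection. It suffices to find free decompositions over $\Sigma$ of arbitrarily small defect.

\medskip\noindent{\bf Step 3: the choice of $K$.}
Fix $\delta>0$. For $x\in\Sigma$ choose $g_x\in G$ whose axis contains $x$, and put $\Sigma^+=\Sigma\cup\{g_xx\mid x\in\Sigma\}$. We will find a finite subtree $K$ and an equivariant map $s:G\Sigma\to V(S)$ such that
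\begin{itemize}
\item[(a)] the map $\sigma:G\Sigma\to T_K$, $\sigma(x)=(s(x),x)$, changes distances in $\Sigma^+$ by less than $\delta$;
\item[(b)] either $K$ is a point, or $\ell_K\ne\ell_T$.
\end{itemize}
Choose any equivariant $s$. If $K$ is large enough, then $\sigma(\Sigma^+)$ lies in one copy of $T$, so (a) holds. If $\ell_K\neq\ell_T$ we are done.

Otherwise, by compactness and continuity, there is a closed subtree $K_0\subseteq K$ of least length with $\ell_{K_0}=\ell_T$. The inverse of the isometry $M_{K_0}\to T$ lifts each $x\in G\Sigma$ to a point $\tilde x$ fixed by $G_x$. The vertices $w$ with $(w,x)=\tilde x$ span a $G_x$-invariant subtree of $S$. As $G_x$ is elliptic in $S$, it fixes one of them. So we can choose $s$ anew to make $\sigma:G\Sigma\to T_{K_0}$ isometric. If $K_0$ is a point, take $K=K_0$. If not, a slightly smaller subtree satisfies (a) by continuity and (b) by the choice of $K_0$.

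\medskip\noindent{\bf Step 4: the free decomposition.}
If $K$ is a point, take $S$ and $s$, with $T_v=T$ and $\{p_e\}=\{p_{\bar e}\}=K_e$. The defect is less than $\delta$ by (a).

Now let $\ell_K\ne\ell_T$. For $x\in\Sigma$ we have $d(\sigma x,g_x\sigma x)<\ell_T(g_x)+\delta\le\ell_K(g_x)+\delta$, so $\sigma x$ is at distance less than $\delta/2$ from $M_K$. If $\sigma x\notin M_K$ then $G_x=\{1\}$. Hence there is an equivariant map $\sigma^*:G\Sigma\to M_K$ within $\delta/2$ of $\sigma$.

Let $X\subset D(M_K)$ be the orbit given by Lemma \ref{lem:discrete}. Let $S^*$ be the graph whose vertices are the $X$-cells of $M_K$, and in which each $\eta\in X$ is an edge joining the cell of its base point to the cell it points into. It is a tree, by Lemma \ref{lem:blocks} with $\theta$ the identity. It has trivial edge stabilizers, and it has no fixed vertex because $M_K$ is minimal. Put $T_v=T$, let both attaching points of the edge $\eta$ be the $\pi$-image of its base point, and send $x\in G\Sigma$ to the cell of $\sigma^*x$. The base points of the edges of a geodesic in $S^*$ occur in order along the corresponding segment of $M_K$. Therefore, for $x,y\in\Sigma$,
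$$d_{S^*}(x,y)\le d(x,\pi\sigma^*x)+d(\sigma^*x,\sigma^*y)+d(\pi\sigma^*y,y)<d(x,y)+3\delta .$$
Lemma \ref{lem:glue} completes the proof. \qed

\section{Proof of the main result}\label{sec:main}
\begin{proof}[Proof of Theorem \ref{thm:main}]
We show that every action $(G,T)$ of finite type satisfying the ACC is approximable. The theorem then follows from \eqref{eq:length}, by including in $\Sigma$ the prescribed points and the points $x,gx,g^2x$ for more and more elements $g$. A non-trivial action of a finitely generated group has a hyperbolic element, which remains hyperbolic in close approximations; this gives the splitting.

A \emph{sub-action} is a pair $(H,Y)$, where $H\leqslant G$ and $Y\subseteq T$ is an $H$-invariant subtree on which $H$ acts with finite type. Call a closed $G$-invariant set $Z\subseteq D(T)$ \emph{good} if every sub-action with $D(Y)\cap Z=\emptyset$ is approximable. We have to prove that the empty set is good.

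\medskip\noindent{\bf Step 1: $D(T)'$ is good.}
If $D(Y)$ misses $D(T)'$, then $\theta(\eta)=H_\eta$ is locally constant on $D(Y)$. On each block it takes a single value $N$. The group $N$ is the kernel of the action of the stabilizer of the block, and the quotient by $N$ acts on the block with trivial arc stabilizers. So $(H,Y)$ is approximable by Lemma \ref{lem:cover}, Proposition \ref{prop:triv} and Lemma \ref{lem:glue}.

\medskip\noindent{\bf Step 2: the intersection of a chain of good sets is good.}
Suppose that $D(Y)$ misses the intersection. Let $\Sigma\subset Y$ be generating for $H$, and let $K$ be its convex hull. The compact set $D(K)$ misses some member $Z$ of the chain. The subtree $HK$ gives a sub-action with $D(HK)=H\cdot D(K)$ disjoint from $Z$. It is approximable and contains $\Sigma$. As $\Sigma$ can be arbitrarily large, $(H,Y)$ is approximable.

\medskip\noindent{\bf Step 3: if $Z$ is good and nowhere dense, then $Z'$ is good.}
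Let $(H,Y)$ be a sub-action with $D(Y)\cap Z'=\emptyset$, and let $\Sigma\subset Y$ be generating. The set $X=Z\cap D(Y)$ is closed in $D(Y)$, $H$-invariant and tame. It is nowhere dense because $D(Y)$ is open in $D(T)$. Let $S$ be the model given by Proposition \ref{prop:model}, and put $T_v=c(v)$.

For an oriented edge $e$, let $\eta$ be the first element of $X_e$ and let $q_e$ be its base point. If $q_e\in c(e_-)$, put $p_e=q_e$. Otherwise $\eta$ points into $c(e_-)$, by \eqref{eq:first}. By Lemma \ref{lem:derived}(ii), the group $H_e=H_\eta$ fixes an arc representing $\eta$. So it fixes a point $p_e\in c(e_-)$ as close to $q_e$ as we wish. Making these choices equivariantly gives a decomposition.

For $x,y\in\Sigma$ the geodesic $e_1\dots e_m$ from $s(x)$ to $s(y)$ is tight. By Lemma \ref{lem:cells}(i), the points $q_{e_1},q_{\bar e_1},\dots,q_{e_m},q_{\bar e_m}$ lie in this order on $[x,y]$. Hence the defect can be made arbitrarily small. Each $(H_v,c(v))$ is a sub-action with $D(c(v))\cap Z=\emptyset$, so it is approximable. By Lemma \ref{lem:glue}, so is $(H,Y)$.

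\medskip
By Steps 1 and 2 and Zorn's lemma there is a minimal good set $Z\subseteq D(T)'$. It is nowhere dense by Lemma \ref{lem:derived}(ii), so $Z'=Z$ by Step 3. The same lemma now shows that $Z=\emptyset$.
\end{proof}

\section{Splittings from unstable actions}\label{sec:unstable}
Let $G$ be finitely generated and let its action on $T$ be minimal and non-trivial. There is a finite subtree $K$ such that every orbit in $D(T)$ meets the compact set $D(K)$. Hence every non-empty closed invariant subset of $D(T)$ contains a minimal one.

\begin{proof}[Proof of Theorem \ref{thm:count}]
Let $X\subseteq Z$ be a minimal non-empty closed invariant set. By Lemma \ref{lem:derived}(i) and minimality, $X$ is tame. Every $X$-cell is a proper subtree, so none of them is $G$-invariant. If $X$ is nowhere dense, Proposition \ref{prop:model} therefore gives a splitting of $G$ over $G_\eta$ for some $\eta\in X$.

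Otherwise $X$ is open, by minimality. Then each $X(c,c')$ is the set of directions of finitely many disjoint arcs. Their total length defines a metric on the set $\overline T$ of cells, and $\overline T$ is the $\R$-tree obtained from $T$ by collapsing each cell to a point. The action on $\overline T$ is non-trivial, and $D(\overline T)$ is equivariantly homeomorphic to $X$. Since $X$ is tame, every arc of $\overline T$ is a finite union of stable arcs, so the ACC holds. Now apply Theorem \ref{thm:main} to $\overline T$.

For the last assertion, suppose that some direction has stabilizer of finite order $n$. The set $Z=\{\eta\mid |G_\eta|\le n\}$ is closed and invariant, and $G$ has countably many finite subgroups. The resulting edge group is finite-by-$\Z^k$, hence virtually abelian.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
We may assume that the action is minimal. Small subgroups of a finitely generated linear group are virtually solvable (\cite{Ti}; see also \cite[Ch.~10]{We}), so it suffices to split $G$ over a small subgroup. Each $G_\eta$ is an increasing union of arc stabilizers, hence small. Its Zariski closure $B_\eta$ in $G$ is therefore virtually solvable.

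Let $X\subseteq D(T)$ be a minimal non-empty closed invariant set. If $X$ is tame, then it carries countably many stabilizers, and Theorem \ref{thm:count} applies. So assume that $X'=X$. In particular, $X$ has no isolated points.

We first show that $B_\eta$ is locally constant on $X$. Let $V_d(\eta)$ be the space of polynomials of degree at most $d$ in the matrix entries that vanish on $G_\eta$. It is cut out by finitely many elements of $G_\eta$, so $V_d(\zeta)\subseteq V_d(\eta)$ for $\zeta$ near $\eta$. Thus $\dim V_d$ is upper semicontinuous and $G$-invariant, hence constant on $X$. It follows that $V_d$ is locally constant on $X$. For large $d$ the zero set of $V_d(\eta)$ in $G$ is $B_\eta$, so $B_\zeta\leqslant B_\eta$ for all $\zeta\in X$ near $\eta$. The Zariski topology is Noetherian, so we can choose $\eta$ with $B_\eta$ minimal. Then $B_\zeta$ is constant near $\eta$, and by minimality of $X$ it is locally constant everywhere.

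Now fix any $\eta\in X$ and put $B=B_\eta$. The orbit of $\eta$ accumulates at $\eta$, and if $g\eta$ is close to $\eta$ then $g$ normalizes $B$. Let $Y$ be a subtree of the completion of $T$ invariant under the normalizer of $B$. Then the distance to $Y$ takes the same value at the base points of all these directions $g\eta$. On an arc representing $\eta$ this distance is piecewise linear, with slope $\pm1$ outside $Y$. So $Y$ contains the interior of some arc representing $\eta$.

Being small, $B$ fixes a point, preserves a line, or fixes an end of the completion of $T$ (see \cite{Ch,CM}). If $B$ fixes a point, take $Y=\Fix(B)$. Then $G_\zeta=B$ for all $\zeta\in X$ near $\eta$. If $B$ fixes no point but preserves a line, then this line is unique and we take it as $Y$. Then $G_\zeta$ is the kernel of the action of $B$ on $Y$ for all $\zeta\in X$ near $\eta$. Both conclusions contradict $\eta\in X'$. Hence $B_\eta$ fixes a unique end $\theta(\eta)$, and $\theta$ is locally constant and equivariant on $X$.

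The stabilizer of an end is small, since the kernel of its translation character is an increasing union of stabilizers of rays. If $\theta$ is constant, then $G$ is small and has a non-zero homomorphism to $\R$. It then maps onto $\Z$ and splits over the kernel. If $\theta$ is not constant, then $G$ preserves no block and no cell, so the tree $S_\theta$ of Lemma \ref{lem:blocks} is a splitting of $G$. Each edge stabilizer preserves a block, so it fixes an end and is small.
\end{proof}

\begin{rem}
Suppose that the ACC holds. If $D(T)'=\emptyset$, then every arc is a finite union of stable arcs. Otherwise, a minimal non-empty closed invariant subset of $D(T)'$ is tame and nowhere dense by Lemma \ref{lem:derived}(ii), and Proposition \ref{prop:model} splits $G$ over the full stabilizer of an unstable arc. This dichotomy is the main step in \cite{G08}, where it is obtained under the two additional hypotheses recalled in the Introduction. Here it requires neither of them, and its proof makes no use of Theorems \ref{thm:Sela} and \ref{thm:G98}.
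\end{rem}

\end{document}
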